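\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\p}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title[Fluctuations in a stochastic model for wave turbulence]
{Gaussian fluctuations in a stochastic model for wave turbulence: kinetic limit in high dimension}
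\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study exact solutions of the damped/driven cubic NLS equation on a large torus, in the scaling where nonlinear transfer, forcing and dissipation balance each other. If the dimension is sufficiently high and the kinetic coupling constant is small but fixed, we prove that the fluctuations of the empirical energy spectrum are asymptotically Gaussian and obey the fluctuating wave kinetic equation, at all kinetic times. No upper bound is imposed on the size of the torus, so the volume may be sent to infinity before the nonlinearity is sent to zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The setting}
The theory of wave turbulence (WT) describes the mean energy spectrum of a large system of weakly interacting waves by a kinetic equation. In a single realisation of the system the spectrum deviates from its mean by a quantity of order (volume)$^{-1/2}$. This paper determines the law of that deviation.
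\smallskip

\noindent{\it The Zakharov--L'vov model.}
We work with the equation proposed in \cite{ZL}, normalised as by Dymov and Kuksin \cite{DK1}:
\be\label{nls}
\p_t u+i\Delta u-i\la\big(|u|^2-2\|u\|^2\big)u=-\nu\,\mathfrak A u+\sqrt\nu\,\p_t\eta,\qquad u(0)=0 .
\ee
Here $x\in\T^d_L=\R^d/L\Z^d$, $\Delta=(2\pi)^{-2}\sum\p_j^2$, $\|u\|^2=L^{-d}\int|u|^2dx$, and
$$
u=L^{-d/2}\sum_{s\in L^{-1}\Z^d}v_s(t)e^{2\pi i s\cdot x},\qquad
\eta=L^{-d/2}\sum_s b(s)\beta_s(t)e^{2\pi i s\cdot x}.
$$
The $\beta_s$ are independent complex Wiener processes with $\EE|\beta_s(t)|^2=2t$. The operator $\mathfrak A$ multiplies $v_s$ by $\ga(s)=1+|s|^{2r}$. We fix integers $l\ge r>d$ and assume that $b$ is analytic in a strip $|\Im s|<c$, with
\be\label{H}
|b(s)|\le C\lan \Re s\ran^{-l}\ \text{ in the strip},\qquad b(s)\ge c\lan s\ran^{-l}\ \text{ on }\R^d .
\ee
An example is $b=\lan s\ran^{-l}$. Since $r>d$, the mass balance and the embedding $H^r\subset L^\infty$ give in the usual way a global solution in $C_tL^2\cap L^2_tH^r$. For each path of the force, a solution in this class is unique.

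The kinetic scaling of \cite{DK1} is
$$
\la=\sqrt{\eps\nu},\qquad t=\tau/\nu,\qquad \nu\to0,\quad L\to\infty,
$$
where $\eps>0$ and the slow time $\tau$ stay fixed.
\smallskip

\noindent{\it The mean spectrum.}
It is shown in \cite{DK1} that the second order truncation of the formal series for $u$ has a mean spectrum which is $\eps^2$-close to a solution of the wave kinetic equation (WKE). This holds for $L\ge\nu^{-2-\delta}$, and also when $L\to\infty$ first. Whether the higher terms of the series have the right size is posed there as Problem~1.1, and is studied further in \cite{DK2}. Grande and Hani \cite{GH} treat exact solutions of \eqref{nls} on times shorter than the kinetic time by a small power of $L$.

For the conservative NLS equation with random data, after the subcritical results \cite{BGHS,CG}, Deng and Hani derived the WKE at the kinetic time \cite{DH1,DH3} and then on its whole lifespan \cite{DH4}. In these works $L$ is a power of $\la^{-1}$. The order of limits in which $L\to\infty$ first is left out, see \cite[\S1.3.3]{DH3}. It was reached by Lukkarinen and Spohn \cite{LS} on a lattice and in equilibrium.
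\smallskip

\noindent{\it Fluctuations.}
By \cite{DH2}, any finite number of modes become independent in the kinetic limit. This does not determine the fluctuations of the spectrum. The latter involves $L^d$ modes, so correlations of size $L^{-d}$ between them contribute at the leading order. A heuristic theory which accounts for such correlations was developed by Guioth, Bouchet and Eyink \cite{GBE}, following \cite{ES}; see also \cite{DB}. The corresponding theorem for the hard sphere gas, the fluctuating Boltzmann equation, is due to Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS}; it is extended to longer times in \cite{OAI}. We know of no such theorem for waves.

\subsection{The results}
Let $\mathcal B$ be the space of real functions $\phi(s)$ which are Fourier transforms of finite measures with compact support. The {\it empirical spectrum} and its {\it fluctuation field} are
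$$
X_\tau(\phi)=\sum_s\phi(s)|v_s(\tau/\nu)|^2,\qquad
\xi_\tau(\phi)=L^{-d/2}\big(X_\tau(\phi)-\EE X_\tau(\phi)\big).
$$

For $s_1+s_2=s_3+s_4$ we write $f_j=f(s_j)$ and set
\begin{gather*}
[f]=f_3+f_4-f_1-f_2,\qquad \omega=|s_1|^2+|s_2|^2-|s_3|^2-|s_4|^2,\\
d\Sigma=\delta(\omega)\,ds_1ds_2ds_4 .
\end{gather*}
The wave kinetic integral $K$ is defined by
$$
\lan\phi,K(m)\ran=\pi\int m_1m_2m_3m_4\,[1/m]\,[\phi]\,d\Sigma,
$$
and the damped/driven WKE is
\be\label{wke}
\p_\tau m=-2\ga m+\eps K(m)+2b^2,\qquad m(0)=0 .
\ee
We use two facts from \cite[Lemma 4.2 and Theorem 4.4]{DK1}. Let $\mathcal C$ be the space of continuous functions with finite norm $\sup\lan s\ran^{2l}|f(s)|$. First, each of the four terms of $K$ is a bounded trilinear map of $\mathcal C$. Second, for small $\eps$ equation \eqref{wke} has a unique solution $m(\tau)$, $\tau\ge0$, which is bounded in $\mathcal C$. It is obtained by a contraction argument, so it is analytic in $\eps$.

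The {\it fluctuating wave kinetic equation} is the linear stochastic equation
\be\label{fwke}
d\xi=\cL_\tau\xi\,d\tau+d\mathcal M,\qquad \xi_0=0,\qquad \cL_\tau=-2\ga+\eps K'(m(\tau)).
\ee
Here $\mathcal M$ is a Gaussian martingale with $d\lan\mathcal M(\phi),\mathcal M(\psi)\ran=Q_\tau(\phi,\psi)\,d\tau$, where
\be\label{Q}
Q_\tau(\phi,\psi)=4\int b^2m\,\phi\psi\,ds+2\pi\eps\int m_1m_2m_3m_4\,[\phi][\psi]\,d\Sigma .
\ee
The first term of $Q_\tau$ comes from the force. The second is generated by the Hamiltonian part of \eqref{nls}.

Let $U(\tau,\sigma)$ be the propagator of $\cL$. Its adjoint acts on bounded functions, since by the first fact above so does
$$
K'(m)^*\phi\,(s_4)=4\pi\int(m_1m_2-m_1m_3-m_2m_3)[\phi]\,\delta(\omega)\,ds_1ds_2 .
$$
By the solution of \eqref{fwke} we mean the centred Gaussian field with covariance
$$
\Gamma(\tau,\phi;\tau',\psi)=\int_0^{\tau\wedge\tau'}Q_\sigma\big(U^*(\tau,\sigma)\phi,\,U^*(\tau',\sigma)\psi\big)\,d\sigma .
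$$

In the three theorems below $d\ge d_0$, where $d_0$ is an absolute constant. Condition \eqref{H} holds, and $0<\eps\le\eps_0(d,r,b)$. The times $\tau,\tau'\ge0$ and the functions $\phi,\psi\in\mathcal B$ are arbitrary.
\medskip

\noindent{\bf Theorem A.} {\it For the solution of \eqref{nls}, as $\nu\to0$ and uniformly in $L\ge\nu^{-2}$,
$$
L^{-d}\,\EE X_\tau(\phi)\to\lan\phi,m(\tau)\ran,\qquad
\EE\,\xi_\tau(\phi)\xi_{\tau'}(\psi)\to\Gamma(\tau,\phi;\tau',\psi).
$$}

\noindent{\bf Theorem B (Main theorem).} {\it Let $\nu\to0$ and $L\ge\nu^{-160d}$, or let first $L\to\infty$ and then $\nu\to0$. Then the finite-dimensional distributions of the field $\xi_\tau(\phi)$ converge to those of the solution of \eqref{fwke}.}
\medskip

Both theorems rest on an estimate for the formal series in $\la$.
\medskip

\noindent{\bf Theorem C.} {\it Let $\nu$ be small, $L\ge\nu^{-2}$ and $n\le\ln^2\nu^{-1}$. Then the terms of order $n$ in the formal series for $L^{-d}\EE X_\tau(\phi)$ and for $\EE\,\xi_\tau(\phi)\xi_{\tau'}(\psi)$ are bounded by $C_{\phi,\psi}(C\eps)^{n/2}$.}
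\medskip

See Theorem~\ref{t_diag}. For the mean this is the bound asked for in \cite[Problem 1.1]{DK1}, in high dimension, for our class of forces, and after summation against $\phi$.

The proof has three parts. In the first we cut each Feynman diagram into 4-edge-connected pieces and bound it by a product of determinants, one for each piece. A lemma on graphs shows that these determinants are large unless the piece consists mostly of long chains. Along the chains the diagrams cancel. The link between diagrams and quadratic forms, and the first cancellations of this kind, are in \cite{DK2}. Our melonic diagrams are the regular couples of \cite{DH1}, our pieces are close to the molecules of that work, and our cancellation is a version of the cancellation of vines in \cite{DH3}.

In the second part we pass from the series to exact solutions. The error of the truncated series is absorbed in the noise by a Girsanov shift, a standard device in the ergodic theory of SPDEs (see \cite{BKS}). So no stability analysis is needed. In the third part we show that the damping makes the solution a quasi-local function of the noise. This removes the upper bound on $L$ and gives Gaussianity.

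Section~\ref{s_diag} introduces the diagrams. Theorems A and B are derived from Theorem~\ref{t_diag} in Sections~\ref{s_mel}--\ref{s_loc}. That theorem is proved in Sections~\ref{s_proof} and~\ref{s_add}.

\subsection{Conclusions}
$\bullet$ If the modes were independent Gaussians, the variance of $\xi_\tau(\phi)$ would be $\int m^2\phi^2ds$. The difference $\Gamma(\tau,\phi;\tau,\phi)-\int m^2\phi^2ds$ solves equation \eqref{e3} below, with $Q_\tau$ replaced by
$$
2\pi\eps\int m_1m_2m_3m_4\,[1/m]\Big([\phi]\sum_{j=1}^4m_j\phi_j-[m\phi^2]\Big)d\Sigma .
$$
So the correlations between modes are driven by the departure $[1/m]$ from detailed balance.

$\bullet$ The constant $d_0$ which we obtain is very large, and the physical dimensions $d=2,3$ are not covered. High dimension is used only in the power counting of Section~\ref{ss_end}.

$\bullet$ The lower bound in \eqref{H} excludes the Schwartz forces of \cite{DK1}. It is needed only for the Girsanov shift. We do not treat large $\eps$, uniformity in $\tau$, or large deviations.

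\subsection{Notation}
We write $\lan s\ran=(1+|s|^2)^{1/2}$, $\lan\phi,f\ran=\int\phi f\,ds$, and
$$
T=\nu^{-1},\qquad N=\lceil\ln^2T\rceil,\qquad B=b^2/\ga .
$$
Constants $C,c>0$ never depend on $\nu,L,\eps$, or on the order $n$ of a diagram. All times $t$ lie in $[0,\tau_*T]$ with a fixed $\tau_*$. The number $\nu$ is small in terms of $\tau_*$ and the test functions. Graphs may have multiple edges.

\section{Formal decomposition of solutions and diagrams}\label{s_diag}

\subsection{The series}
Let us multiply $u$ by an adapted phase $e^{i\vartheta(t)}$, where $\vartheta$ is absolutely continuous. This adds the term $i\dot\vartheta u$ to the equation and rotates the increments $d\beta_s$, which preserves the law of the force. So the law of the process $(|v_s(t)|)_s$ does not change if $\|u\|^2$ in \eqref{nls} is replaced by any deterministic real function $\varkappa(t)$.

Here we take $\varkappa=\EE|u|^2$ in the sense of formal series. That is, we write $u=\sum\la^nu^{(n)}$ and $\varkappa^{(n)}=\sum_{n_1+n_2=n}\EE u^{(n_1)}\bar u^{(n_2)}$. The term $u^{(0)}$ solves \eqref{nls} with $\la=0$, and
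\be\label{rec}
(\p_t+i\Delta+\nu\mathfrak A)u^{(n+1)}=i\!\!\sum_{n_1+n_2+n_3=n}\!\!u^{(n_1)}u^{(n_2)}\bar u^{(n_3)}-2i\!\!\sum_{n_1+n_2=n}\!\!\varkappa^{(n_1)}u^{(n_2)}
\ee
with zero initial data. We need two kinds of quantities of order $n$:
\begin{itemize}
\item[(I)] $L^{-d}\sum_s\phi(s)\,\EE\,v_s^{(n_1)}(t)\,\bar v_s^{(n_2)}(t)$, where $n_1+n_2=n$, and either $\phi\in\mathcal B$ or $\phi=\lan s\ran^{2l}$;
\item[(II)] the coefficient of $\la^n$ in $L^{-d}\Cov(X_\tau(\phi),X_{\tau'}(\psi))$, where $\phi,\psi\in\mathcal B$.
\end{itemize}

\subsection{Diagrams}
We ignore for the moment the terms with $\varkappa$, iterate \eqref{rec} and apply Wick's formula. The result is a sum over the following objects.

A {\it diagram} $G$ has one {\it mark} in case (I) and two marks in case (II). Each mark is the parent of the roots of two ternary trees, of charges $+$ and $-$. In case (I) these trees have $n_1$ and $n_2$ vertices, and in both cases there are $n$ vertices in all. A vertex $x$ of charge $\sigma_x$ has three ordered children, of charges $\sigma_x,\sigma_x,-\sigma_x$. Each child is a vertex or a leaf. The leaves are split into pairs of opposite charges.

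We view $G$ as a directed graph on its vertices and marks, and require it to be connected. It has edges of two kinds.
\begin{itemize}
\item The {\it branch} of a vertex joins it to its parent. It points to the parent if the charge is $+$, and away from the parent otherwise.
\item A {\it pairing} joins the parents of two paired leaves. It points to the parent of the $+$ leaf.
\end{itemize}
Every vertex has two incoming and two outgoing edges, and every mark has one of each.

The marks carry the times of the observables. Each vertex $x$ has a time $t_x>0$, smaller than that of its parent. For an edge $e$ from $x$ to $y$ we put $\theta_e=t_y-t_x$ and call $|\theta_e|$ its {\it length}.

A {\it flow} assigns momenta $k_e\in\R^d$ to the edges so that inflow equals outflow at every vertex and mark. The branches, together with one pairing in case (II), form a spanning tree. We take the momenta of the other $n+1$ pairings as coordinates on the space of flows. The {\it amplitude} of a diagram with given times is
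\be\label{ampl}
A(G,t)=\prod_x(i\sigma_x)\int e^{i\Om(k)}F(k)\,dk,\qquad \Om(k)=\sum_e\theta_e|k_e|^2 .
\ee
The function $F$ is the product of the following factors:
\begin{itemize}
\item $e^{-\nu\ga(k_e)|\theta_e|}$ for each branch;
\item $B(k_e)\big(e^{-\nu\ga(k_e)|t_x-t_y|}-e^{-\nu\ga(k_e)(t_x+t_y)}\big)$ for each pairing with ends $x,y$;
\item the test function of each mark, evaluated at the momentum through it.
\end{itemize}
Let $A_L$ be the same expression with the integral replaced by the Riemann sum over $(L^{-1}\Z^d)^{n+1}$. The contribution of $G$ to (I) or (II) is $\int A_L(G,t)\,dt$.

A vertex is a {\it cut vertex} if deleting it disconnects $G$ as a topological space. Then its edges split into two pairs, each with one incoming and one outgoing edge. The side which does not contain its branch is called {\it lower}.

\begin{lemma}
The quantities {\rm(I)} and {\rm(II)} equal $\sum_G\int A_L(G,t)\,dt$, where the sum is over the diagrams without cut vertices.
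\end{lemma}
\begin{proof}
A lower side without marks is a diagram for $\EE u\bar u$, and it can be attached to its vertex in two ways. So, by induction on the order, the terms with $\varkappa$ in \eqref{rec} remove exactly the diagrams which have such a lower side. This settles case (I).

In case (II), consider a remaining diagram which has cut vertices, and let $x$ be the latest of them. Remove $x$ together with its lower side, which contains a mark. What is left is a one-mark diagram $G'$. It has no cut vertices: the lower side of such a vertex would have to carry $x$, so that vertex would be later than $x$.

Now fix $G'$, the lower side of $x$ and all the times, and sum over the ways to insert $x$ in $G'$. It can be inserted on a branch which crosses the time $t_x$, or on a leaf whose parent is later than $t_x$. In each case $x$ remains the latest cut vertex. If both ends of a pairing are later than $t_x$, the insertions on its two leaves give opposite terms. An insertion on an edge which crosses $t_x$ gives a common amplitude, multiplied by the charge of $x$. That charge is $+$ or $-$ according as the edge points to the future or to the past. The two kinds of edges are equally many, so the sum vanishes.
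\end{proof}

From now on diagrams have no cut vertices.

\subsection{Pieces}
Every edge cut of $G$ has as many edges in one direction as in the other. In particular it is even, and the two edges of a 2-edge cut carry the same momentum. We use the cactus structure of these minimal cuts \cite{DKL}, which is as follows.

Call two vertices equivalent if no 2-edge cut separates them, and let $S$ be an equivalence class. Each component of $G\setminus S$ is attached to $S$ by exactly two edges. Replacing it, together with these edges, by a single edge, we make $S$ a 4-regular, 4-edge-connected directed graph. It has no loops, since $G$ has no cut vertices. We call this graph a {\it piece}, and denote by $|S|\ge2$ the number of its vertices. The part of $G$ which was replaced by an edge $e$ of $S$ is the {\it dressing} of $e$.

An edge of $S$ is {\it marked} if its dressing contains a mark. Every piece has one or two marked edges. The dressing of an unmarked edge $e$ is a chain
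\be\label{chain}
f_0,\ \Sigma_1,\ f_1,\ \dots,\ \Sigma_j,\ f_j\qquad(j\ge0).
\ee
Here the $f_i$ are edges of $G$, all with the momentum $k_e$. Each $\Sigma_i$ is a piece, together with the dressings of all its edges but one. These pieces are the {\it insertions} on $e$. The pieces are arranged in a tree, and each piece is an insertion on at most one unmarked edge.

A flow on $G$ is determined by the momentum of one mark and by a flow on each piece modulo constant flows, and these data are free. Moreover,
\be\label{split}
\Om=\sum_S\Om_S,\qquad \Om_S(k)=\sum_{e\in S}\theta_e|k_e|^2 ,
\ee
and $\Om_S$ does not change if a constant flow is added to $k$. Both facts about $\Om$ follow by collecting the coefficient of each $t_x$.

A piece with two vertices is a {\it melon}, and the length of its edges is its {\it lag}. A diagram is {\it melonic} if all its pieces are melons.

\begin{theorem}\label{t_diag}
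Let $d\ge d_0$, $L\ge T^2$ and $n\le2N$. Each of the quantities {\rm(I), (II)} equals $M_n+R_n$, where $M_n$ is the sum of $\int A(G,t)\,dt$ over its melonic diagrams, and
$$
|M_n|\le C_{\phi,\psi}\,C^nT^{n/2},\qquad |R_n|\le C_{\phi,\psi}\,C^nT^{n/2-c}.
$$
The constants $C$ and $c$ depend only on $d$, $r$ and $b$.
\end{theorem}

Since $\la^nT^{n/2}=\eps^{n/2}$, this contains Theorem C.

\section{Limiting behaviour of melonic diagrams}\label{s_mel}

Melonic diagrams have even order. In case (I) we now sum $M_n$ over $n_1+n_2=n$.

\begin{proposition}\label{p_mel}
For each $j$, as $\nu\to0$, the number $\nu^jM_{2j}$ tends to the coefficient of $\eps^j$ in $\lan\phi,m(\tau)\ran$ in case {\rm(I)}, and to the coefficient of $\eps^j$ in $\Gamma(\tau,\phi;\tau',\psi)$ in case {\rm(II)}.
\end{proposition}

\begin{proof}
In this proof the test functions may be any smooth functions with bounded derivatives.
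\smallskip

\noindent{\it Step 1: existence of the limits.}
For a melon with lag $\theta_S$ we have $\Om_S=\pm2\theta_S\,p_S\cdot q_S$, where $p_S,q_S$ are differences of its momenta. These variables and the momentum $s$ of the first mark are coordinates on the flows. Fix $s$. The derivatives of $F$ are integrable in the other coordinates, with integrals $O(\lan s\ran^{-2l-2r})$. So by Parseval's identity the integral over these coordinates is
$$
O\Big(\lan s\ran^{-2l-2r}\prod_S\lan\theta_S\ran^{-d}\Big),
$$
and the same holds for its derivatives in $s$.

Take as time variables the lags and one slow time $\nu t_x$ for each melon. By dominated convergence, $\nu^jM_{2j}$ tends to $\lan\phi,m_j(\tau)\ran$ in case (I), and to $\lan\phi,g_j^\psi(\tau,\tau')\ran$ in case (II). Here $m_j$ and $g^\psi_j$ are smooth functions in $\mathcal C$. In the limit the lags are of order one, while distinct melons are separated by times of order $T$. Introduce the formal series $\tilde m=\sum\eps^jm_j$ and $g^\psi=\sum\eps^jg_j^\psi$.
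\smallskip

\noindent{\it Step 2: differentiation.}
We differentiate a melonic sum with respect to the time $t$ of its latest mark. If the two marks have equal times, we move both. Terms of three kinds appear.
\begin{itemize}
\item[(a)] The test function of a moving mark is multiplied by $-2\nu\ga$.
\item[(b)] A pairing with both ends at moving marks is replaced by $2\nu b^2$. In case (I) this gives $2\nu\lan\phi,b^2\ran$. In case (II) the two marks merge in one of two ways, and we get $4\nu$ times the one-mark melonic sum for the function $b^2\phi\psi$.
\item[(c)] A child $x$ of a moving mark has the time $t_x=t$.
\end{itemize}

To compute (c), put $a_s=e^{-it|s|^2}v_s$. Let $\cD_t$ be the real derivation of polynomials in $a,\bar a$ which is defined by $\cD_ta_{s_4}=iL^{-d}\sum e^{it\omega}a_1a_2\bar a_3$. Attaching $x$ to the mark $\phi$ in all ways replaces $X(\phi)$ by $\la$ times
$$
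\cD_tX(\phi)=\tfrac i2L^{-d}\sum[\phi]\,e^{it\omega}a_1a_2\bar a_3\bar a_4 .
$$
The vertex $x$ forms a melon with a vertex $y$, whose time is $t-\theta$. By Step 1 we may assume, in the limit, that $y$ is later than all the remaining vertices, and later than a mark with a smaller slow time. We may also neglect the damping on $[t-\theta,t]$. Then attaching $y$ in all ways amounts to applying $\la\cD_{t-\theta}$ to the product of the observables at the moving marks.

The condition that $x$ and $y$ form a melon has a simple meaning. The remaining factors $a,\bar a$ are split into pairs, each with one factor from $x$ and one from $y$, and separate melonic diagrams hang from these pairs. So each pair contributes $\tilde m$, except that a pair connected to the mark $\psi$ contributes $g^\psi$. There are two possibilities.

If $\cD_{t-\theta}$ acts on $\cD_tX(\phi)$, we get three pairs. Acting on $a_1$ gives the term $2iL^{-d}e^{-i(t-\theta)\omega}\tilde m_2\tilde m_3\tilde m_4$, and similarly for the other three factors. The total per unit volume is
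\be\label{col1}
\int e^{i\theta\omega}\,\tilde m_1\tilde m_2\tilde m_3\tilde m_4\,[1/\tilde m]\,[\phi]\,ds_1ds_2ds_4 .
\ee
In case (II) we get the derivative of this cubic form at $\tilde m$ in the direction $g^\psi$.

If the marks have equal times, $\cD_{t-\theta}$ may also act on $X(\psi)$. Then we get four pairs, in four ways, and the total is
\be\label{col2}
\int e^{i\theta\omega}\,\tilde m_1\tilde m_2\tilde m_3\tilde m_4\,[\phi][\psi]\,ds_1ds_2ds_4 .
\ee

The exchange $(s_1,s_2)\leftrightarrow(s_3,s_4)$ reverses the sign of $\omega$ and preserves the rest of both integrands. So integration over $\theta>0$ replaces $e^{i\theta\omega}$ by $\pi\delta(\omega)$. Then \eqref{col1} becomes $\lan\phi,K(\tilde m)\ran$. The term \eqref{col2} occurs twice, since $x$ may be a child of either mark.
\smallskip

\noindent{\it Step 3: the equations.}
As $\la^2=\eps\nu$, we have shown that $\tilde m$ solves \eqref{wke}, that
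\be\label{e2}
\p_\tau g^\psi(\tau,\tau')=\cL_\tau g^\psi(\tau,\tau')\qquad\text{for }\tau>\tau',
\ee
and that at equal times
\be\label{e3}
\frac d{d\tau}\lan\phi,g^\psi\ran=\lan\phi,\cL_\tau g^\psi\ran+\lan\psi,\cL_\tau g^\phi\ran+Q_\tau(\phi,\psi).
\ee
These are identities of formal series with zero initial data, understood in the Duhamel form with respect to $e^{-2\ga\tau}$. They determine the coefficients recursively. The Taylor series of $m$ and $\Gamma$ satisfy the same identities, so the coefficients agree.
\end{proof}

\section{Exact solutions on tori of polynomial size}\label{s_gir}

Here we prove Theorem A for $T^2\le L\le T^{200d}$. Let $|u|_l^2=\sum\lan s\ran^{2l}|v_s|^2$. This is an algebra norm, with a constant independent of $L$.

Theorem~\ref{t_diag}, with $\phi=\lan s\ran^{2l}$ and $n_1=n_2=n\le N$, gives
$$
\EE|\la^nu^{(n)}(t)|_l^2\le CL^d(C\eps)^n .
$$
The term $u^{(n)}$ is a polynomial of degree $2n+1$ in Gaussian variables. By hypercontractivity \cite{Jan}, if $\eps_0$ is small, then
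\be\label{hyp}
\big(\EE|\la^nu^{(n)}(t)|_l^8\big)^{1/8}\le L^d\,4^{-n},\qquad n\le N .
\ee

Put $\tilde u=\sum_{n\le N}\la^nu^{(n)}$ and $\varkappa=\sum_{n\le N}\la^n\varkappa^{(n)}$. The function $\varkappa$ is real. By \eqref{rec}, $\tilde u$ solves \eqref{nls} with $\|u\|^2$ replaced by $\varkappa$ and with an additional adapted term $\mathcal R$. This term is a sum of $O(N^3)$ products of total order greater than $N$. By \eqref{hyp},
$$
\EE|\mathcal R(t)|_l^2\le L^C2^{-N}.
$$
In other words, $\tilde u$ is the exact solution which corresponds to the shifted noise
$$
\beta_s(t)+\int_0^th_s\,dt',\qquad h_s=\frac{\hat{\mathcal R}_s}{\sqrt\nu\,b(s)} .
$$
For an adapted $h$, the total variation distance between the laws of $\beta$ and $\beta+\int h$ is at most $\big(\EE\int\sum_s|h_s|^2dt\big)^{1/2}$. This follows from the Girsanov bound for the relative entropy and Pinsker's inequality; see \cite[Appendix A]{BKS}. By \eqref{H} the distance is at most $L^C2^{-N/2}$, which is smaller than any power of $\nu$. By pathwise uniqueness, the laws of $\tilde u$ and of the exact solution are at least as close.

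The fourth moments of $X_\tau(\phi)$ are at most $L^C$ for both processes, by \eqref{hyp} and by the mass balance. So the means and covariances of $X$ for the two processes differ by $O(\nu^k)$ for every $k$. In those of $\tilde u$, the terms of total order greater than $N$ are also $O(\nu^k)$, by \eqref{hyp}. Thus each of the two quantities in Theorem A equals
$$
\sum_{n\le N}\la^n(M_n+R_n)+O(\nu).
$$
If $\eps_0$ is small, Theorem~\ref{t_diag} shows that $\sum\la^nR_n=O(\nu^c)$, and that $\sum\la^nM_n$ is dominated by a geometric series. Proposition~\ref{p_mel} and the analyticity of $m$ and $\Gamma$ in $\eps$ now give the assertion.

\section{Large tori and the central limit theorem}\label{s_loc}

In this section we take $\varkappa=0$, and constants may depend on $\tau_*$ and on the test functions. We regard $u$ as a periodic function on $\R^d$. The force is $\eta=\check b*W$, where $W$ is an $L$-periodic cylindrical Wiener process. By \eqref{H}, $|\check b(x)|\le Ce^{-c|x|}$.

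\subsection{Dependence on distant noise}
For $z\in\R^d$ and a small constant $c_0$ put
$$
\chi(x)=e^{-c_0\nu\lan x-z\ran},\qquad |f|^2_{j,\chi}=\sum_{i\le j}\int\chi|\nabla^if|^2dx .
$$
The derivatives of $\chi$ are $O(c_0\nu\chi)$. So integration by parts gives
\be\label{gard}
2\Re\int\chi\bar f\,(-i\Delta f-\nu\mathfrak Af)\,dx\le-c\nu|f|^2_{r,\chi}.
\ee
The nonlinearity drops out of the It\^o formula for $|u|^2_{0,\chi}$. The It\^o correction is $O(\nu T^d)$, and the quadratic variation of the martingale term grows at the rate $O(\nu|u|^2_{0,\chi})$. Hence for every $p$, uniformly in $z$ and in $L\ge T^2$,
\be\label{apri}
\EE\Big(\sup_t|u|^2_{0,\chi}+\nu\int|u|^2_{r,\chi}\,dt\Big)^p\le C_pT^{dp}.
\ee

\begin{lemma}\label{l_loc}
Let $R\ge T^{16d}$. Let $u,u'$ be solutions with periods at least $4R$, adapted to a common filtration. Assume that their noises $W,W'$ coincide in the ball $|x-z|<2R$. Then $\EE|u(t)-u'(t)|^2_{0,\chi}\le C_kR^{-k}$ for every $k$.
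\end{lemma}
\begin{proof}
Put $w=u-u'$. For a unit cube $Q$ let $M_Q=\int_Q(|u|^2+|u'|^2)$ and $\chi_Q=\max_Q\chi$. We apply the It\^o formula to $|w|_{0,\chi}^2$. The It\^o correction is at most $T^Ce^{-c\nu R}$, and the nonlinear term is at most
$$
C\sum_Q\chi_QM_Q\|w\|^2_{L^\infty(Q)}\le C\sum_Q\chi_QM_Q\|w\|_{L^2(Q)}\|w\|_{H^r(Q)} .
$$
By \eqref{apri}, the cubes outside the ball $|x-z|<R$ contribute at most $T^Ce^{-c\nu R}$ to the expectation of the time integral.

We stop the process when $M_Q>R^{1/8}$ for one of the other cubes. By \eqref{apri} this happens with probability at most $C_pR^{d-p/16}$, for every $p$. Before the stopping time these cubes contribute at most $c\nu|w|^2_{r,\chi}+CTR^{1/4}|w|^2_{0,\chi}$, and the first term is absorbed by \eqref{gard}. So by Gronwall's lemma the stopped process satisfies
$$
\EE|w|^2_{0,\chi}\le T^C\exp\big(CT^2R^{1/4}-c\nu R\big)\le C_kR^{-k}.
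$$
On the exceptional event we use \eqref{apri} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Proof of Theorems A and B}
Let $\phi(s)=\int e^{2\pi is\cdot y}\mu(dy)$. Then $X_\tau(\phi)=\int_{\T^d_L}Y(z)\,dz$, where $Y$ is the stationary field
$$
Y(z)=\Re\int_{z+[0,1]^d}\bar u(x)\int u(x+y)\,\mu(dy)\,dx .
$$
By \eqref{apri}, $\|Y(z)\|_{L^p}\le C_pT^d$. Under the assumptions of Lemma~\ref{l_loc}, interpolation gives $\|Y(z)-Y'(z)\|_{L^2}\le C_kR^{-k}$.

Let $Y_R(z)$ be the conditional expectation of $Y(z)$, given the noise in the ball $|x-z|<2R$. Resampling the noise outside this ball, we get
\be\label{YR}
\|Y(z)-Y_R(z)\|_{L^2}\le C_kR^{-k}\qquad\text{for }T^{16d}\le R\le L/4 .
\ee

Let $\tilde Y$ be the field which corresponds to $(\tau',\psi)$. Then
$$
L^{-d}\EE X_\tau(\phi)=\EE Y(0),\qquad
\EE\,\xi_\tau(\phi)\xi_{\tau'}(\psi)=\int_{\T^d_L}\Cov\big(Y(0),\tilde Y(z)\big)\,dz .
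$$
By \eqref{YR} with $R=|z|/5$, the last integrand is $O(|z|^{-k})$ for $|z|\ge5T^{16d}$.

Now let $L>L_0\ge T^{200d}$. Couple the solutions of periods $L$ and $L_0$ so that their noises agree for $|x|<L_0/4$. For $|z|\le L_0/100$ we compare the two integrands by Lemma~\ref{l_loc}, with $R=L_0/100$. For larger $|z|$ we use their decay. We find that the two quantities above, computed for $L$ and for $L_0$, differ by $O(L_0^{-1})$. With $L_0=T^{200d}$, Theorem A now follows from Section~\ref{s_gir}. We also see that for fixed $\nu$ both quantities converge as $L\to\infty$.

To prove Theorem B, consider a linear combination $\xi$ of finitely many variables $\xi_\tau(\phi)$. It has the form $L^{-d/2}\int(Y-\EE Y)\,dz$, with a field $Y$ which has the properties above. Let $L\ge T^{160d}$ and $R=L^{1/10}$. By \eqref{YR}, replacing $Y$ with $Y_R$ changes $\xi$ by $O(L^{-1})$ in $L^2$.

Split the torus into equal cubes with sides between $5R$ and $10R$. Then the modified $\xi$ is a sum of $O(L^dR^{-d})$ variables, each with $L^p$-norm $O(L^{-d/2}R^dT^d)$. Families of these variables are independent if their cubes are not adjacent. So the cumulant of order $p\ge3$ is at most
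$$
C_pL^dR^{-d}\big(L^{-d/2}R^dT^d\big)^p\le C_pL^{0.9d-0.4dp+p/160},
$$
which tends to zero. The variance converges, by the previous paragraph and Theorem A. This proves Theorem B for both orders of limits. \qed

\section{Proof of Theorem \ref{t_diag}}\label{s_proof}

We omit the factors $C_{\phi,\psi}$ and write $C^n$ for $C^{n+1}$. Since $n\le2N$, any fixed power of $n$ is smaller than any fixed positive power of $T$.

\subsection{From sums to integrals}
Put
$$
\bar F(k)=\prod_{\rm pairings}\lan k_e\ran^{-2r}\prod_{e\in G}e^{-\nu|\theta_e|\ga(k_e)/2},\qquad
\cE=\prod_{e\in G}e^{-\nu|\theta_e|/4}.
$$
For complex $|\zeta|\le c$ we have $\Re\ga(k+\zeta)\ge\ga(k)/2$. So $F$ is analytic, and
\be\label{maj}
|F|\le C^n\bar F(k)\quad\text{if each $k_e$ is moved by a complex vector of norm $\le c$.}
\ee
This also holds for $\phi=\lan s\ran^{2l}$. Indeed, this function is a sum of at most $C^n$ monomials of degree $\le2l$ in the coordinates, and these are absorbed by the factors $B$.

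We apply Poisson's formula to $A_L$. In the term with index $w\ne0$ we shift each scalar coordinate by $\pm ic\nu/(n+1)$. The growth of $e^{i\Om}$ is compensated by the damping in $\bar F$, so this term is at most $C^ne^{-c\nu L|w|/(n+1)}$. There are at most $(Cn)^n$ diagrams, and $\nu L\ge T$. So replacing all the $A_L$ by $A$ makes an error $O(e^{-\sqrt T})$.

\subsection{Determinants}
Let $\Om$ be a real symmetric bilinear form and $P$ a positive one. Put $D(\Om,P)=\prod\max(1,|\mu_j|)$, where the $\mu_j$ are the eigenvalues of $\Om$ with respect to $P$. Equivalently,
\be\label{minor}
D(\Om,P)=\max\Big(1,\ \sup\frac{|\det\Om(f_i,g_j)|}{\vol_P(f)\vol_P(g)}\Big).
\ee
The supremum is over pairs of linearly independent families of equal size, and $\vol_P$ is the volume which a family spans. Hence, if $P\le P'$,
\be\label{comp}
D(\Om,P')\le D(\Om,P)\le D(\Om,P')\det P'/\det P .
\ee
We apply this to scalar flows. For a piece $S$ we set $D_S=D(\Om_S,\sum_{e\in S}k_e^2)$. Recall that, in the coordinates given by the complement of a spanning tree, the determinant of $\sum_ek_e^2$ is the number of spanning trees. So it is at most $C^n$.

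\begin{lemma}\label{l_det}
$|A(G,t)|\le C^n\cE\prod_SD_S^{-d/2}$.
\end{lemma}
\begin{proof}
The function $F$ contains one factor $B$ for each coordinate, possibly multiplied by a monomial. The product of all the other factors is the Fourier transform of a measure of total variation at most $C^n\cE$. Each coordinate factor decays like $\lan k\ran^{-2r}$, together with all its derivatives. By the inversion formula for the windowed Fourier transform, it is an integral of the functions $e^{-|k-k_0|^2+iy\cdot k}$ against an integrable density in $(k_0,y)$. For a product of such functions the integral \eqref{ampl} is Gaussian. This gives
$$
|A|\le C^n\cE\,|\det(1-i\Om)|^{-d/2}\le C^n\cE\,D(\Om,I)^{-d/2},
$$
where $I$ is the sum of squares of the coordinates.

Let $P_S=\sum(k_e-k_{e'})^2$, where the sum is over the pairs of edges which meet at a vertex of $S$. Let $P_0=s^2+\sum_SP_S$, where $s$ is the momentum of a mark. This form is positive and has integer coefficients, so $\det P_0\ge1$. Both $I$ and $P_0$ are bounded by the form $C\sum_{e\in G}k_e^2$, whose determinant is at most $C^n$. By \eqref{comp} and \eqref{split},
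$$
D(\Om,I)\ge C^{-n}D(\Om,P_0)=C^{-n}\prod_SD(\Om_S,P_S).
$$
Finally, $P_S\le C\sum_{e\in S}k_e^2$, so $D(\Om_S,P_S)\ge C^{-|S|}D_S$ by \eqref{minor}.
\end{proof}

A {\it rung} of a piece is a pair of vertices which are joined by exactly two edges and are not incident to a marked edge. The length of these two edges is its {\it lag}. A rung $\{x,y\}$ is {\it inner} if there are rungs $\{x',y'\}$ and $\{x'',y''\}$, all three disjoint, such that $xx'$, $yy'$, $xx''$, $yy''$ are edges.

Inner rungs line up in ladders. A ladder cannot close up, since $S$ has a marked edge. So each maximal ladder ends with two rungs which are not inner. Let $h_0(S)\ge1$ be the number of vertices outside the inner rungs. If we delete the inner rungs and join up the sides of the ladders, we get a 4-regular graph on $h_0$ vertices. Therefore
\be\label{count}
\#\{\text{pieces with given $|S|$ and $h_0$}\}\le C^{|S|}n^{Ch_0}.
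\ee

\begin{lemma}\label{l_lag}
$D_S\ge C^{-|S|}\prod\lan{\rm lag}\ran$, where the product is over the inner rungs of $S$. For a melon, $D_S\ge c\lan{\rm lag}\ran$.
\end{lemma}
\begin{proof}
The graph $S$ stays connected when the double edges of the inner rungs are deleted. Choose a spanning tree which avoids them. Let $f_i$ be the 2-cycle of the $i$-th inner rung, and let $g_i$ be the fundamental cycle of one of its two edges. Then $\Om_S(f_i,g_j)=\pm{\rm lag}_i\,\delta_{ij}$. The $f_i$ are orthogonal and have norm $\sqrt2$. The $g_i$ are coordinate vectors, so any family of them spans a volume at most $C^{|S|}$. Now apply \eqref{minor} to the rungs with lag $\ge1$. For a melon use any two of its edges in the same way.
\end{proof}

\subsection{Clusters, nodes and links}
Absolute constants $J$ (large) and $\alpha$ (small) will be chosen in Section~\ref{ss_end}, and we will have $d\ge1/\alpha$. Put
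$$
\ell_j=T^{(j+1)\alpha}\quad(0\le j\le J),\qquad \ell=\ell_J .
$$
We fix the times. The {\it clusters} of a piece are its components with respect to the edges of length $\le\ell$. An inner rung is {\it regular} if it is a cluster and its lag is at most $\ell_0$. Let $h\ge h_0$ be the number of vertices outside the regular rungs.

In the rest of this subsection, $|S|\ge3$ and $S$ has at least two clusters. An edge with length in $(\ell_0,\ell]$ is not incident to a regular rung, so there are at most $4h$ such edges. Take the least $j<J$ for which at most $4h/J$ edges have length in $(\ell_j,\ell_{j+1}]$. We call these edges {\it intermediate}, the shorter ones {\it short}, and the longer ones {\it long}.

The {\it nodes} are the components of $S$ with respect to the short edges. Contracting them and deleting the loops, we get a graph $H$. It has at least two nodes, and all its degrees are at least 4. A {\it bead} is a node of degree 4 whose edges can be split into two {\it pairs}, each consisting of two oppositely directed edges to one and the same node. We fix such a splitting. The following lemma is proved in Section~\ref{s_add}.

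\begin{lemma}\label{l_graph}
Let $H$ be a connected loopless directed graph, in which every node has equal in- and out-degrees, both at least $2$. Assign any times to its nodes, and let $\Om_H(f,g)=\sum\theta_ef_eg_e$. Then there are flows $f_i,g_i$, $1\le i\le\rho$, with values in $\{0,\pm1\}$, and with the following properties.
\begin{itemize}
\item The matrix $\Om_H(f_i,g_j)$ is triangular.
\item Its $i$-th diagonal entry is $\pm\theta_{e_i}$ or $\pm2\theta_{e_i}$ for some edge $e_i$, and no edge occurs more than twice among the $e_i$.
\item One plus the total degree of the nodes which are not beads is at most $C\rho$, with an absolute constant $C$.
\end{itemize}
\end{lemma}

Give to each node the time of one of its vertices. Let $\Om'$ be the form $\Om_S$ computed with these times, so that $\|\Om_S-\Om'\|\le2n\ell_j$. In Lemma~\ref{l_graph} we keep only the indices for which $e_i$ is long. Their number is $\rho'\ge\rho-8h/J$.

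The flows $f_i,g_i$ lift to flows on $S$ with entries $O(n)$, and this does not change the matrix. So the product of the $\rho'$ largest singular values of $\Om'$ is at least $(\ell_{j+1}/Cn^3)^{\rho'}$. The singular values of $\Om_S$ and $\Om'$ differ by at most $2n\ell_j$. Hence
\be\label{rank}
D_S\ge\Big(\frac{\ell_{j+1}}{Cn^4\ell_j}\Big)^{\rho'}\ge T^{\alpha\rho'/2}.
\ee

A bead is {\it good} if its four edges are long and none of its vertices is incident to a marked edge. All the other nodes are {\it bad}. Let $N_1$ be the total degree of the bad nodes. There is a marked edge, so $N_1\ge4$. At most $4+8h/J$ beads are bad. So by Lemma~\ref{l_graph}, with an absolute constant $C_1\ge1$,
\be\label{N1}
N_1\le C_1(\rho'+h/J).
\ee

Suppose that the branch of a vertex $x\in S$ begins an unmarked edge of $S$. The ancestors of $x$ lead to a mark, so they must leave the dressing through the other end of that edge. Thus the other end is an ancestor of $x$, and is later than $x$. We apply this to the latest vertex of a good bead. Its branch must leave the bead, so at least one pair of a good bead {\it ascends}, that is, leads to later times.

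A {\it link} is a vertex $x$ of a good bead, such that both edges $e_1,e_2$ of one of the pairs are attached to $x$, and $e_1$ begins with the branch of $x$. This pair ascends. We follow it to the {\it next node}. As long as the current node is a good bead, we leave it through its other pair, which must ascend. This path ends at a bad node. The link $x$ is {\it closed} if the path meets another bead which contains a link.

The paths of two links which are not closed end with different pairs. So at most $N_1$ links are not closed. If $x$ is closed, the lines of ancestors which start from the far ends of $e_1$ and $e_2$ follow the path, and both pass through the next link on it. So these two ends lie in the same ternary tree.

A cluster is {\it small} if it has at most two vertices and is not a regular rung. We introduce three more numbers:
\begin{itemize}
\item $N_2$, the number of small clusters whose latest vertex is a link;
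\item $N_3$, the number of vertices in the clusters of size at least $3$;
\item $N_4$, the number of inner rungs with lag greater than $\ell_0$.
\end{itemize}

\begin{lemma}\label{l_h}
There are at most $N_1+N_2$ one-vertex clusters, and
$$
h\le C_2(N_1+N_2+N_3+N_4)
$$
with an absolute constant $C_2\ge1$.
\end{lemma}
\begin{proof}
Consider a good bead with at most two vertices. Either each of its pairs is attached to a single vertex, and then its latest vertex is a link. Or it is a rung, and each pair has one edge at each of its vertices. In the second case we call it a rung bead.

So a small cluster which contains no bad node, and which is not counted in $N_2$, is a rung bead. This proves the first assertion. If such a cluster is an inner rung, it is counted in $N_4$. Otherwise one of its neighbouring nodes is not a rung bead, and there are three possibilities for that neighbour.
\begin{itemize}
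\item It is bad.
\item It is a good bead in a cluster of size at least 3.
\item It is a good bead in a cluster of size at most 2, and one of its vertices is adjacent to both vertices of our rung.
\end{itemize}
No vertex of an inner rung is adjacent to both ends of another double edge. So in the third case the cluster of the neighbour is small, and it contains a bad node or is counted in $N_2$. A good bead has at most two neighbours, and the bad nodes have at most $N_1$ neighbours in all. The bound on $h$ follows.
\end{proof}

\subsection{Cancellation}
An unmarked edge of a piece is {\it clean} if every insertion on it consists of one cluster, all of whose times are at a distance greater than $\ell$ from the times of both ends of the edge. A link $x$ is {\it active} if the following conditions hold:
\begin{itemize}
\item it is closed, and is the latest vertex of a small cluster;
\item $e_1$, $e_2$ and all the edges inside the next node are clean.
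\end{itemize}
For an active link the lengths of $e_1$ and $e_2$ exceed $\ell$, and differ by at most $n\ell_j\le\ell$. Let $\theta_x$ be the smaller of them.

\begin{lemma}\label{l_cancel}
The diagrams with given times which contribute to {\rm(I)}, or to {\rm(II)}, split into classes. Within a class the pieces, their times, the active links and $\cE$ are the same, and
$$
\Big|\sum_{G\in{\rm class}}A(G,t)\Big|\le C^n\cE\prod_{x\ {\rm active}}\frac{\ell^3}{\theta_x}.
$$
\end{lemma}

\begin{proof}
{\it Step 1: flips.}
Let $x$ be an active link. By cleanness, each insertion on $e_1$ or $e_2$ is entirely earlier or entirely later than $t_x$. Those on $e_1$ are later, since they contain ancestors of $x$.

Write the dressing of $e_2$ in the form \eqref{chain}, starting from $x$. In this chain the early insertions precede the late ones. Indeed, otherwise there would be a block of late insertions whose two neighbours are not later than $t_x$, and the ancestors of its vertices could not leave it. So exactly one edge $f_i$ leads from a time $\le t_x$ to a later vertex. Call that vertex $y_2$, and let $y_1$ be the parent of $x$.

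Let $\cT$ be the subtree which hangs from $x$ through $f_0$. Let $\cT'$ be the subtree which hangs from $y_2$ through $f_i$. Either may be a single leaf. Their charges are $\sigma_x$ and $-\sigma_x$, their leaves are paired among themselves, and all their vertices are earlier than $t_x$. We call $\cT\cup\cT'$ the {\it cap} of $x$.

The {\it flip} at $x$ makes three changes, and keeps all the times.
\begin{itemize}
\item $\cT$ takes the place of $x$ as a child of $y_1$.
\item $x$, with the opposite charge, takes the place of $\cT'$ as a child of $y_2$.
\item $\cT'$ takes the place of $\cT$ as a child of $x$, and the other two children of $x$ are exchanged.
\end{itemize}
In terms of pieces, the flip moves the early insertions from $e_2$ to $e_1$, and the branch of $x$ from $e_1$ to $e_2$. It is an involution. It preserves the pieces with their marked edges, the set of active links, and the total length of the edges of $G$.

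As $x$ is closed, $y_1$ and $y_2$ lie in the same ternary tree. So the flip also preserves $n_1$ and $n_2$ in case (I). Flips at different links alter different edges, and they commute. The classes are the orbits of the flips.
\smallskip

\noindent{\it Step 2: the sum over a class.}
We identify the flows of the diagrams in a class through the momentum of a mark and the flows on the pieces modulo constants. By \eqref{split}, the phase $\Om$ is then common to the class. Fix one diagram of the class, and put $q_x=k_{e_1}-k_{e_2}$.

The factor of $F$ for the edge $f_i$ is a product of two terms. One is the factor which this edge would have if its later end were at the time $t_x$, and we count it as a part of the cap. The other is $e^{-\nu\ga(k_{e_2})(t_{y_2}-t_x)}$. The flipped diagram factorises in the same way at $y_1$. So a flip reverses the sign of the amplitude, adds $q_x$ to all the momenta in the cap, and changes nothing else.

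Let $F(k;\zeta)$ be the function $F$ with $\zeta_x$ added to the momenta in the cap of $x$, for each active link $x$. Up to a constant of modulus one, the sum over the class is
$$
\int e^{i\Om(k)}\Phi(k)\,dk,\qquad
\Phi(k)=\sum_{\iota_x\in\{0,1\}}(-1)^{\sum\iota_x}F\big(k;(\iota_xq_x)_x\big).
$$
For the links with $|q_x|\le c/n$ we estimate the difference in $\zeta_x$ by Cauchy's inequality and \eqref{maj}. For the other links we use the triangle inequality. This gives
\be\label{Phi}
|\Phi(k+iw)|\le C^n\prod_x(Cn|q_x|)\sum_{G\in{\rm class}}\bar F_G(k)
\ee
for every real flow $w$ which has $|w_e|\le c$ on all edges and $q_x(w)=0$ for all $x$.
\smallskip

\noindent{\it Step 3: shift of the contour.}
Let $o_x$ be the cycle of $S$ formed by $e_1$, $e_2$ and a path of short edges in the next node, with $o_x=1$ on $e_1$ and $e_2$. We extend it to a flow on $G$ which is constant on each dressing.

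The next node is a good bead, and only one of its pairs descends. So the cycles of different links of one piece have no common edges. We also have $q_{x'}(o_x)=0$ for all $x,x'$. Hence we may keep all the $q_x$ fixed and shift the contour of integration by
$$
iw=i\sum_xw_xo_x,\qquad w_x=\ell^{-2}\operatorname{sign}(\theta_{e_1})\,q_x/|q_x| .
$$
Then $|e^{i\Om(k+iw)}|=\exp\big(-2\sum_xw_x\cdot\Om_S(k,o_x)\big)$, and
$$
\Om_S(k,o_x)=\theta_{e_1}q_x+\sum_e\delta_ek_e .
$$
Here $e$ runs over $e_2$ and the edges of the path. On the path $\delta_e=\pm\theta_e$, while $\delta_{e_2}=\theta_{e_1}+\theta_{e_2}$. In all cases $|\delta_e|\le\ell$. The left side does not change if a constant flow is added on $S$. So in each term of \eqref{Phi} we may take for $k_e$ the momenta of the corresponding diagram.

By cleanness, the edges $f_i$ in the dressing of $e$ have total length at least $|\delta_e|$. So the damping in $\bar F_G$ is at most $\cE\prod_ee^{-\nu|\delta_e||k_e|^{2r}/4}$, where the product is over all such edges $e$ of all active links. Since $r>d\ge1/\alpha$,
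$$
2\ell^{-2}|\delta_e||k_e|-\tfrac14\nu|\delta_e||k_e|^{2r}\le2\ell^{-1}(8T)^{1/(2r-1)}\le C .
$$
Thus the terms with $\delta_e$ cost only $C^n$. Finally,
$$
Cn|q_x|\exp\big(-2\ell^{-2}\theta_x|q_x|\big)\le\ell^3/\theta_x ,
$$
and the remaining factors $\lan k_e\ran^{-2r}$ are integrable.
\end{proof}

\subsection{End of the proof}\label{ss_end}
Flips preserve the measure $dt$. So we may replace each amplitude by its average over the class. We take the geometric mean of the bounds in Lemmas~\ref{l_cancel} and~\ref{l_det}, with the weights $3/4$ and $1/4$. The averaged amplitude is then at most
\be\label{final}
C^n\cE\prod_{x\ {\rm active}}\big(\ell^3/\theta_x\big)^{3/4}\prod_SD_S^{-d/8}.
\ee
We will have $d\ge64$. For a melon we apply Lemma~\ref{l_lag}. For a larger piece with several clusters we apply Lemma~\ref{l_lag} to one factor $D_S^{-d/16}$ and \eqref{rank} to the other. This gives
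\be\label{DS}
D_S^{-d/8}\le C^{|S|}\,T^{-\alpha d(\rho'+N_4)/32}\prod_{\text{regular rungs}}\lan{\rm lag}\ran^{-2}.
\ee
For a piece with $|S|\ge3$ and one cluster we only use that $D_S\ge1$.
\smallskip

\noindent{\it Splitting of the time domain.}
Fix $G$. We split the domain of integration according to the signs of the $\theta_e$ and the positions of the $|\theta_e|$ among the scales $\ell_j$, for all edges of all pieces. There are $C^n$ parts.

Consider a link counted in $N_2$ which is closed but not active. It has a {\it witness}, that is, an insertion which violates cleanness. Either the witness has several clusters, or it has one cluster and a vertex within $\ell$ of a vertex of $S$. Different links have different witnesses. We also fix the witnesses and these pairs of vertices, at the cost of a factor $n^2$ for each link.
\smallskip

\noindent{\it Integration.}
We integrate along the following forest on the vertices of $G$.
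\begin{itemize}
\item[(a)] One edge in each melon and in each regular rung, with the weight $\lan{\rm lag}\ran^{-2}$. It costs $C$.
\item[(b)] A spanning tree in each of the other clusters. Each of its edges costs $2\ell$.
\item[(c)] The shorter of the edges $e_1,e_2$ of each active link. It costs
$$
C\int_0^{\tau_*T}(\ell^3/\theta)^{3/4}d\theta\le\ell^3T^{1/4}.
$$
\item[(d)] The chosen pair of vertices for each witness with one cluster. It costs $2\ell$.
\end{itemize}
This is indeed a forest. An edge (c) goes from the latest vertex of a cluster to a later vertex of the same piece, and at most one such edge leaves each cluster. The edges (d) follow the tree of pieces.

We connect the components of the forest to the marks by edges of $G$. Because of the factor $\cE$, each of these edges costs $CT$. So each cluster, with a melon counted as one cluster, costs $CT$, and each edge (c) or (d) saves a factor $\ell^3T^{-3/4}$. If a witness has several clusters, we give the factor $T^{-1}$ to its link and the factor $T$ to the witness.

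Now we divide by $T^{n/2}$ and collect the factors which belong to each piece. A melon contributes $C$. This remains true if it receives the factor $T$. Indeed, its lag then exceeds $\ell$, and $\ell^{2-d/8}\le T^{-1}$ for the value of $d_0$ chosen below. A piece with $|S|\ge3$ and one cluster has $h=|S|$, and contributes at most
$$
C^{|S|}\ell^{|S|}T^{1-|S|/2}\le C^{|S|}\ell^{h}T^{-h/6}.
$$

Consider a piece with $|S|\ge3$ and several clusters. A cluster of size $i$ gives $T^{1-i/2}$. By Lemma~\ref{l_h}, the product of these factors is at most $T^{(N_1+N_2)/2-N_3/6}$. At least $N_2-N_1$ of the links counted in $N_2$ are closed, and each of them saves $\ell^3T^{-3/4}$. Using \eqref{DS}, and allowing for the factor $T$, we see that the piece contributes at most $C^{|S|}\ell^{5h}T^\Lambda$, where
\begin{align*}
\Lambda&=\frac{N_1+N_2}2-\frac{N_3}6-\frac34(N_2-N_1)-\frac{\alpha d}{32}(\rho'+N_4)+1\\
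&\le-\frac16(N_1+N_2+N_3+N_4)+2N_1-\frac{\alpha d}{32}\rho' .
\end{align*}
Here we used that $N_1\ge4$ and $\alpha d\ge32$. We now choose the constants:
$$
J=\lceil24C_1C_2\rceil,\qquad \alpha=\frac1{120\,C_2(J+1)},\qquad d_0=\frac{64C_1}\alpha .
$$
By \eqref{N1} and Lemma~\ref{l_h}, for $d\ge d_0$ we have
$$
\Lambda\le-\frac h{6C_2}+\frac{2C_1h}J\le-\frac h{12C_2},\qquad \ell^{5h}=T^{h/(24C_2)} .
$$
So every piece with $|S|\ge3$ contributes at most $C^{|S|}T^{-ch_0(S)}$, where $c=1/(24C_2)$. Thus the integral of \eqref{final} over the times is at most
$$
C^nT^{n/2}\prod_{|S|\ge3}T^{-ch_0(S)} .
$$

\noindent{\it Summation.}
A diagram is determined by the following data: the plane tree which records how the pieces are inserted in each other; the sizes of the pieces; the positions of the marks; the roles of the four edges at each vertex; and the pieces themselves. There are $C^n$ choices for all the data but the last. By \eqref{count}, the sum of $T^{-ch_0}$ over the pieces of a given size $|S|\ge3$ is at most $C^{|S|}T^{-c/2}$.

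Hence the melonic diagrams contribute at most $C^nT^{n/2}$. All the others together contribute at most $C^nT^{n/2-c/2}$. The theorem is proved. \qed

\section{Addendum: proof of Lemma \ref{l_graph}}\label{s_add}

Let $H$ have $V$ nodes and $E$ edges. Choose a maximal family of disjoint pairs of oppositely directed parallel edges, and let $p$ be the number of these pairs. Deleting them, we get a graph $H'$ with $E'=E-2p$ edges and $p'$ components. In $H'$ parallel edges have the same direction. We give two constructions, and take the one which yields more flows.
\smallskip

\noindent{\it First construction.}
Choose $p'-1$ of the deleted pairs which connect the components of $H'$. For each of the other $p-p'+1$ pairs let $o_i$ be its 2-cycle. Let $c_i$ be a cycle through one of its two edges, which otherwise uses only $H'$ and the connecting pairs. If $\theta_i$ is the value of $\theta$ on an edge of this pair, then
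$$
\Om_H(o_i,c_j)=\pm\theta_i\delta_{ij},\qquad \Om_H(o_i,o_j)=0,
$$
and $\Om_H(o_i,f)=0$ for every flow $f$ on $H'$.

Next we order the edges of $H'$. Let $F_1$ consist of the edges which close no cycle with earlier edges, and $F_2$ of those which close no cycle with later edges. Both are spanning forests, with $V-p'$ edges each. For $e\notin F_1\cup F_2$ let $f_e$ be a cycle formed by $e$ and earlier edges, and $g_e$ a cycle formed by $e$ and later edges. Then $\Om_H(f_e,g_e)=\pm\theta_e$, and $\Om_H(f_e,g_{e'})=0$ if $e$ precedes $e'$.

So the matrix with the rows $(o_i),(f_e),(c_i)$ and the columns $(c_i),(g_e),(o_i)$ is triangular, with the required diagonal. Its size is
\begin{align*}
\rho_1&=2(p-p'+1)+E'-2(V-p')+|F_1\cap F_2|\\
&=E-2V+2+|F_1\cap F_2| .
\end{align*}

Call an edge of $H'$ {\it plain} if it has no parallel edge in $H'$, and both its ends have degree 4 in $H$. A plain edge shares an end with, or is joined by an edge to, at most 24 other plain edges. So a greedy choice gives plain edges $e_i=x_iy_i$, $1\le i\le\mu$, which form an induced matching in $H'$, and there are at most $25\mu$ plain edges in all.

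We order the edges of $H'$ as follows. First come the edges at the nodes $y_i$, other than the $e_i$. Then come the $e_i$, and then all the rest. In this order $e_i$ is the first edge at $x_i$ and the last edge at $y_i$. Hence $e_i\in F_1\cap F_2$, and
$$
\rho_1\ge E-2V+2+\mu .
$$

\noindent{\it Second construction.}
Take a maximal family of disjoint pairs of parallel edges in $H'$, and let $\rho_2$ be the number of these pairs. Their 2-cycles $f_i=g_i$ give a diagonal matrix with the entries $2\theta_{e_i}$. At most $3\rho_2$ edges of $H'$ have a parallel edge.
\smallskip

\noindent{\it Conclusion.}
All the degrees are even and at least 4, and $\sum(\deg-4)=2(E-2V)$. So the nodes of degree at least 6 have total degree at most $6(E-2V)$. Therefore
$$
E'\le6(E-2V)+3\rho_2+25\mu .
$$
A node of degree 4 which is isolated in $H'$ is a bead. So the nodes which are not beads have total degree at most $6(E-2V)+8E'\le C\max(\rho_1,\rho_2)$. Since $\rho_1\ge2$, the lemma follows. \qed

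\end{document}
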